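\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath,mathrsfs}
\usepackage[left=1in,right=1in,top=1.1in,bottom=1.1in]{geometry}
\usepackage{hyperref}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\TV{\mathrm{TV}}
\newcommand{\sx}{\mathsf x}
\newcommand{\su}{\mathsf u}
\newcommand{\sv}{\mathsf v}
\newcommand{\kvar}{k\text{-var}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newtheorem{assumptionalt}{Assumption}
\newenvironment{assumptionp}[1]{\renewcommand\theassumptionalt{#1}\assumptionalt}{\endassumptionalt}
\numberwithin{equation}{section}

\begin{document}
\title[Conservation laws with rough sources]{Scalar conservation laws with nonlinear rough sources}
\author{Claude}
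\date{Autonomous unpublished manuscript}

\begin{abstract}
We study scalar conservation laws whose source is a nonlinear function of the solution multiplied by a rough signal. Earlier pathwise theories require the source to be affine in the solution. In one space dimension, for a convex flux no flatter than $|u|^{k+1}$, we prove that entropy solutions extend continuously to all geometric $\alpha$-H\"older rough paths with $\alpha+1/k>1$. The extension is a flow that is $L^1$-Lipschitz on bounded data. For Burgers' equation every $\alpha>0$ is allowed. The threshold is sharp: for the flux $|u|^{k+1}$, continuity can fail along almost every fractional Brownian path with Hurst index $H<1-1/k$.

The proof combines the Doss--Sussmann transformation with a weighted $L^1$ estimate, whose weight is an optimal Young integral over monotone paths. As an application, we show that the It\^o equation with a smooth, convex, non-affine flux $A$, with $A''$ bounded, has a continuous stochastic flow for every smooth noise coefficient if and only if $A''$ never vanishes. In three or more dimensions, the counterexample applies to every smooth flux that is non-affine in all directions.
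\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background and motivation}

This paper is concerned with scalar conservation laws forced by a rough signal,
\begin{equation}\label{e:main}
du+\partial_xA(u)\,dt=g(x,u)\,d\mathbf X_t,\qquad u|_{t=0}=u_0\in L^\infty(\T).
\end{equation}
Here $\T=\R/\mathbb Z$, the driver $\mathbf X$ is a geometric $\alpha$-H\"older rough path over $\R^m$, and $g=(g_1,\dots,g_m)$ is smooth and \emph{nonlinear} in $u$. If the driver is a smooth path $\mathrm X$, Kruzhkov's theory \cite{Kru} gives a unique entropy solution. Its stability estimate contains the factor $\exp(C\int|\dot{\mathrm X}|\,dt)$, which is lost in the rough limit.

For a Brownian motion $B$, the It\^o equation
\begin{equation}\label{e:ito}
du+\partial_xA(u)\,dt=g(x,u)\,dB_t
\end{equation}
was studied by Holden--Risebro \cite{HR}, and its well-posedness is due to Feng--Nualart \cite{FN} and Debussche--Vovelle \cite{DV}. The basic estimate is $\E\|u_t-\tilde u_t\|_{1}\le\|u_0-\tilde u_0\|_1$. The expectation removes a stochastic integral over which one has no pathwise control.

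Two questions lead us to Eq.~\eqref{e:main}.

(a) \emph{Does Eq.~\eqref{e:ito} generate a stochastic flow?} It\^o's theory defines the solution outside a null set that depends on $u_0$. To treat the equation as a random dynamical system, one needs a version that is almost surely continuous in $u_0$. Kolmogorov's criterion is not available in infinite dimensions, and the construction of such versions for SPDEs with nonlinear noise is an old problem (see Flandoli \cite{Fla}). As far as we know, it has been open even for the inviscid Burgers equation.

(b) \emph{Is the solution a continuous function of the noise?} This would give Wong--Zakai approximations for all initial data at once. It would also give a meaning to Eq.~\eqref{e:main} for noises that are not semimartingales, such as fractional Brownian motion (fBm).

Both questions have positive answers when the source is affine in $u$. Additive noise can be subtracted; see E--Khanin--Mazel--Sinai \cite{EKMS}, and Saussereau--Stoica \cite{SaSt} for fBm. The closest earlier work is that of Friz--Gess \cite{FG}, who treat affine rough noise by a change of unknown and construct a random dynamical system. Rough \emph{fluxes} are covered by Lions--Perthame--Souganidis \cite{LPS}, Gess--Souganidis \cite{GS} and Deya et al.\ \cite{DGHT}. For nonlinear sources, an obstruction was pointed out in \cite{LPS}: a nonlinear change of unknown does not preserve shock speeds. In Hofmanov\'a \cite{Hof}, which has a rough flux and a nonlinear source, the source is handled by It\^o calculus. The situation is better for scalar parabolic equations, where the local pathwise theory of Hairer--Pardoux \cite{HP} has recently been made global \cite{ES,SS}. These results rely on parabolic smoothing.

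We obtain three results. Say that a convex flux has order $k\ge1$ if $A'(z')-A'(z)\ge c(z'-z)^k$ for $z<z'$ in bounded sets. The model is $A(u)=|u|^{k+1}$.

First, Eq.~\eqref{e:main} is well posed for all bounded data whenever
\begin{equation}\label{e:young}
\alpha+\frac1k>1,
\end{equation}
and its solutions form a flow that is $L^1$-Lipschitz on bounded data (Theorem~\ref{thm:wp}). For a uniformly convex flux, $k=1$ and the driver may be arbitrarily rough.

Second, the threshold is sharp. For a flux as flat as $|u|^{k+1}$ at one point, a suitable $g\in C_c^\infty(\R)$, and almost every fBm path with $H+1/k<1$, the solution map has no continuous extension (Theorem~\ref{thm:ill} and Corollary~\ref{cor:fbm}).

Third, we answer (a) for smooth, convex, non-affine fluxes with bounded $A''$. A continuous stochastic flow exists for every $g$ if and only if $A''>0$ everywhere (Theorem~\ref{thm:flow}). Thus the answer is yes for Burgers' equation, but no in general. Already the flux $u^4$ with a single Brownian motion gives a counterexample, and so does every non-degenerate smooth flux in dimension $d\ge3$ (Remark~\ref{rem:multi}). We do not decide the borderline case $\alpha+1/k=1$. For Brownian noise we also leave open non-convex fluxes that have only simple inflection points, and general fluxes in dimension two.

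Our starting point is the method of Li--Zhang--Zhang \cite{LZZ} for reflected backward SDEs with rough drivers, which develops that of Diehl--Friz \cite{DF}. They compose the solution with the inverse flow of the rough term. This Doss--Sussmann map is increasing, so it preserves a one-sided constraint and the sign of the measure that enforces it. On short intervals it is close to the identity, which yields estimates that are uniform over smooth approximations of the driver. In our setting, the Lax condition on shocks takes the place of the constraint, and the entropy dissipation takes the place of the reflection.

The difficulty is that the transformed equation is not a conservation law, since its shocks must keep their original speeds. There is therefore no classical stability theorem to apply. We prove one as follows. The difference of two ordered solutions is transported at a speed lying between their two characteristic speeds. It thus crosses each family of characteristics in one direction only. Along the way it is amplified by the exponential of an integral against the driver. After the Doss--Sussmann transformation this is a Young integral, and its integrand has finite $k$-variation by the smoothing effect of the flux. This explains \eqref{e:young}. Maximizing the integral over all monotone ways of crossing gives a weight for which the $L^1$ distance decreases.

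Weighted $L^1$ functionals that are monotone across approaching waves go back to Liu--Yang \cite{LY} and Bressan--Liu--Yang \cite{BLY}. The smoothing effect in $k$-variation, without a source, is due to Bourdarias--Gisclon--Junca \cite{BGJ}. In our counterexample a shock runs through small oscillations of the kind used by Junca \cite{Jun}, which we tune to the driver. The accumulation of infinitely many small gains is in the spirit of Gassiat's example \cite{Gas} for reflected rough differential equations.

\subsection{Structure of the paper}
Section~\ref{sec:prelim} fixes notation and recalls estimates on rough flows. Section~\ref{sec:rough} proves well-posedness above the threshold and ill-posedness below it. Section~\ref{sec:app} treats Brownian and fractional noise. Appendix~\ref{app:A} states the classical results on entropy solutions that we use, and Appendix~\ref{app:B} proves a path property of fBm.

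\section{Preliminaries}\label{sec:prelim}
\subsection{Notations and basic definitions}

{\it Spaces of functions:} Functions on $\T$ are identified with $1$-periodic functions on $\R$. We write
\begin{itemize}
\item $\|\cdot\|_1$ for the norm of $L^1(\T)$, and $\TV(u)$ for the total variation of $u$ on $\T$;
\item $\mathcal B_R:=\{u\in L^\infty(\T):\|u\|_\infty\le R\}$, always equipped with the $L^1$ distance;
\item $\|f\|_{\kvar;I}:=\sup\big(\sum_i|f(x_{i+1})-f(x_i)|^k\big)^{1/k}$, the supremum being over finite increasing sequences in the interval $I$;
\item $A[z,z']:=\int_0^1A'(z+\theta(z'-z))\,d\theta$ for the divided difference of $A$, and $g[x;z,z']$ for that of $g(x,\cdot)$.
\end{itemize}

{\it Rough paths:} Fix $T>0$ and $\alpha\in(0,1)$. The space $\mathscr C^\alpha$ of geometric $\alpha$-H\"older rough paths is the closure of the step-$\lfloor1/\alpha\rfloor$ lifts of smooth paths $[0,T]\to\R^m$ for the distance
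\[
\varrho_\alpha(\mathbf X,\widetilde{\mathbf X}):=\max_{1\le j\le\lfloor1/\alpha\rfloor}\ \sup_{s<t}\frac{|\mathbf X^{(j)}_{s,t}-\widetilde{\mathbf X}^{(j)}_{s,t}|}{|t-s|^{j\alpha}}.
\]
We denote by $\|\mathbf X\|_\alpha$ the distance to the constant path, and we identify a smooth path with its lift. A scalar path that is H\"older of some order larger than $\alpha$ has a canonical lift in $\mathscr C^\alpha$. See \cite{FV}.

{\it Entropy solutions:} For a smooth path $\mathrm X$, let $S^{\mathrm X}_{s,t}u_0$ be the entropy solution of \eqref{e:main} at time $t$ with datum $u_0$ at time $s$. Let $\Sigma_h$ be the entropy semigroup of $\partial_tu+\partial_xA(u)=0$.

\subsection{Property of rough flows}

\begin{assumptionp}{$(H_g)$}\label{Hg}
The function $g:\T\times\R\to\R^m$ is smooth, and bounded together with each of its derivatives.
\end{assumptionp}

For $\mathbf X\in\mathscr C^\alpha$, let $\phi_{s,t}(x,v)$ solve the rough differential equation
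\begin{equation}\label{e:flow}
\phi_{s,t}(x,v)=v+\int_s^tg(x,\phi_{s,r}(x,v))\,d\mathbf X_r,
\end{equation}
and let $\psi_{s,t}(x,\cdot)$ be the inverse of $\phi_{s,t}(x,\cdot)$. The following estimates are standard; see \cite[Chapters~10 and~11]{FV}, with $x$ treated as an additional constant coordinate.

\begin{lemma}\label{lem:flow}
Suppose \ref{Hg} holds and $\|\mathbf X\|_\alpha,\|\widetilde{\mathbf X}\|_\alpha\le K$. There is $C=C(g,\alpha,T,K)$ such that, for $s\le t\le t'\le T$,
\[
\|\phi_{s,t'}-\phi_{s,t}\|_{C^2_b(\T\times\R)}\le C|t'-t|^\alpha,\qquad C^{-1}\le\partial_v\phi_{s,t}\le C.
\]
Moreover, the flow $\widetilde\phi$ driven by $\widetilde{\mathbf X}$ satisfies $\|\phi_{s,t}-\widetilde\phi_{s,t}\|_\infty\le C\varrho_\alpha(\mathbf X,\widetilde{\mathbf X})|t-s|^\alpha$.
\end{lemma}

\section{Rough conservation laws}\label{sec:rough}

\subsection{Well-posedness of rough conservation laws}\label{subsec:wp}

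Throughout this subsection we assume \ref{Hg} and the following.

\begin{assumptionp}{$(H_{A,k})$}\label{HA}
The flux $A$ is of class $C^2$, and $k\ge1$ is a real number.
\begin{itemize}
\item[(A1)] For every $R>0$ there is $c_R>0$ such that $A'(z')-A'(z)\ge c_R(z'-z)^k$ whenever $-R\le z<z'\le R$.
\item[(A2)] Either $A''$ is bounded, or $g$ does not depend on $x$.
\end{itemize}
\end{assumptionp}

We begin with a smooth driver $\mathrm X$ such that $\|\mathrm X\|_\alpha\le K$, and with data in $\mathcal B_R$. The positive constants $C,c,h_0$ may depend on $A,g,k,\alpha,T,K,R$, but on no other norm of $\mathrm X$ or of the data.

Until Theorem~\ref{thm:wp} we also assume that $A''>0$. This is no restriction for the estimates \eqref{e:bounds}, \eqref{e:lip} and \eqref{e:split}, which are the only ones used afterwards. Indeed, the fluxes $A(u)+\varepsilon u^2$, $\varepsilon\in(0,1]$, satisfy \ref{HA} with uniform constants, and for a fixed smooth driver we may let $\varepsilon\to0$ by Proposition~\ref{prop:kru}(i).

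Let $(\sx_t,\su_t)(y,z)$ be the characteristic starting from $(y,z)$ at time $s$:
\begin{equation}\label{e:char}
\dot\sx=A'(\su),\qquad\dot\su=g(\sx,\su)\dot{\mathrm X}.
\end{equation}
In the Doss--Sussmann variable $\sv_t:=\psi_{s,t}(\sx_t,\su_t)$, this system reads
\begin{equation}\label{e:char2}
\dot\sx=A'(\phi),\qquad\dot\sv=-A'(\phi)\frac{\partial_x\phi}{\partial_v\phi},\qquad\text{where }\phi=\phi_{s,t}(\sx,\sv).
\end{equation}
The derivative of the driver no longer appears.

\begin{lemma}[Smooth case]\label{lem:smooth}
Let $u_0\in\mathcal B_R$ and $u_t:=S^{\mathrm X}_{s,t}u_0$. Then
\begin{equation}\label{e:bounds}
\|u_t\|_\infty\le C,\qquad\TV(u_t)\le C(1+\TV(u_0)).
\end{equation}
Moreover, there is $h_0\in(0,1]$ such that, if $u_0$ is smooth and $0<h\le h_0$, the left-continuous version of $u_{s+h}$ satisfies
\begin{equation}\label{e:smoothing}
\|u_{s+h}\|_{\kvar;I}\le C\Big(1+\frac{|I|}h\Big)\quad\text{for every bounded interval }I\subset\R.
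\end{equation}
\end{lemma}

\begin{proof}
By (A2) and Lemma~\ref{lem:flow}, we have $|\dot\sv|\le C(1+|\sv|)$ in \eqref{e:char2}. Hence $\sv$ and $\su$ are bounded by $C$ for $|z|\le R$. On this range the right-hand side of \eqref{e:char2} is bounded in $C^1$ with respect to $(\sx,\sv)$. Consequently,
\begin{equation}\label{e:charlip}
\begin{gathered}
(t,y,z)\mapsto(\sx_t,\sv_t)\text{ is $C$-Lipschitz on }[s,T]\times\R\times[-R,R],\\
|D_{(y,z)}(\sx_t,\sv_t)-\mathrm{Id}|\le C(t-s).
\end{gathered}
\end{equation}

Let $u_0$ be smooth. By Proposition~\ref{prop:kru}(ii),
\[
(x,u_t(x))=(\sx_t,\su_t)(Y,u_0(Y)),\qquad Y=Y(t,x),
\]
where $Y(t,\cdot)$ is nondecreasing and $Y(t,x+1)=Y(t,x)+1$. For $x<x'$, write $y\le y'$ for the corresponding values of $Y$, and set $z:=u_0(y)$, $z':=u_0(y')$. Then
\begin{equation}\label{e:incr}
|u_t(x')-u_t(x)|\le C(y'-y)+C|z'-z|.
\end{equation}
This proves \eqref{e:bounds} for smooth data. The general case follows by mollification.

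Now let $t=s+h$. If $h_0$ is small, \eqref{e:charlip} and Lemma~\ref{lem:flow} give $\partial_z\su_r\ge\frac12$ and $|\partial_y\sx_r|\le2$ for $r\in[s,t]$. Integrating the first equation of \eqref{e:char} and using (A1), we obtain
\[
ch|z'-z|^k\le|\sx_t(y,z')-\sx_t(y,z)|\le(x'-x)+2(y'-y).
\]
Since $|Y(t,x)-x|\le Ch$, the set $Y(t,I)$ has diameter at most $|I|+Ch$. We sum over a partition of $I$ and use \eqref{e:incr}. This gives
\[
\|u_t\|_{\kvar;I}\le C(|I|+h)+C(1+|I|/h)^{1/k},
\]
which implies \eqref{e:smoothing}.
\end{proof}

The next proposition is the central estimate. It controls the $L^1$ distance during one time scale.

\begin{proposition}\label{prop:scale}
Assume $\alpha+1/k>1$. Let $h\in(0,1]$, $s+h\le T$ and $V\ge1$. Suppose that $u^0_1,u^0_2\in\mathcal B_R$ satisfy
\begin{equation}\label{e:V}
\|u_i^0\|_{\kvar;I}\le V\Big(1+\frac{|I|}h\Big)\quad\text{for every bounded interval }I.
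\end{equation}
Then, with $C$ depending also on $V$,
\[
\|S^{\mathrm X}_{s,s+h}u^0_1-S^{\mathrm X}_{s,s+h}u^0_2\|_1\le e^{Ch^\alpha}\|u^0_1-u^0_2\|_1.
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} We reduce to smooth ordered data. Take $s=0$ and write $\phi_t:=\phi_{0,t}$. The functions $u_1^0\wedge u_2^0$ and $u_1^0\vee u_2^0$ satisfy \eqref{e:V} with $2V$, and they have the same $L^1$ distance as $u^0_1$ and $u^0_2$. By comparison, we may therefore assume $u_1^0\le u_2^0$. Mollification preserves both the order and \eqref{e:V}, so by Proposition~\ref{prop:kru}(i) we may also assume that the data are smooth.

Let $u_1\le u_2$ be the solutions, and let $Y_1,Y_2$ be the feet of their characteristics, as in Proposition~\ref{prop:kru}(ii). Set $w:=u_2-u_1\ge0$ and $b:=A[u_1,u_2]$. Then
\begin{equation}\label{e:w}
\partial_tw+\partial_x(bw)=g[x;u_1,u_2]\dot{\mathrm X}\,w,\qquad A'(u_1)\le b\le A'(u_2).
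\end{equation}

\textbf{Step 2.} We estimate the growth rate in \eqref{e:w} along monotone paths. Define
\[
\ell_t(x,v_1,v_2):=\log\int_0^1\partial_v\phi_t(x,v_1+\theta(v_2-v_1))\,d\theta.
\]
By \eqref{e:flow} and Lemma~\ref{lem:flow},
\begin{equation}\label{e:ell}
\partial_t\ell_t(x,v_1,v_2)=g[x;\phi_t(x,v_1),\phi_t(x,v_2)]\dot{\mathrm X}_t,\qquad\|\ell_{t'}-\ell_t\|_{C^1_b}\le C|t'-t|^\alpha.
\end{equation}
For $y=(y_1,y_2)\in\R^2$, set
\[
Z(t,y):=\big(\sx_t(y_1,u_1^0(y_1)),\ \sv_t(y_1,u_1^0(y_1)),\ \sv_t(y_2,u_2^0(y_2))\big),\qquad F(t,y):=(\partial_t\ell_t)(Z(t,y)).
\]
When $y=(Y_1,Y_2)(t,x)$, both characteristics pass through $x$ at time $t$. Hence
\begin{equation}\label{e:F}
F(t,Y_1,Y_2)=g[x;u_1,u_2]\dot{\mathrm X}_t.
\end{equation}

Let $\Gamma(t,y)$ be the set of step functions $\gamma:[0,t]\to\R^2$ such that $\gamma^1$ is nondecreasing with $\gamma^1\le y_1$, and $\gamma^2$ is nonincreasing with $\gamma^2\ge y_2$. For such $\gamma$ put $D(\gamma):=(y_1-\gamma^1_0)+(\gamma^2_0-y_2)$. We claim that, for $t\le h$,
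\begin{equation}\label{e:youngbound}
\Big|\int_0^tF(r,\gamma_r)\,dr\Big|\le C_1h^\alpha\Big(1+\frac{D(\gamma)}h\Big).
\end{equation}
By \eqref{e:charlip}, \eqref{e:V} and the monotonicity of $\gamma^1,\gamma^2$, the path $Z_r:=Z(r,\gamma_r)$ has $k$-variation at most $C(1+D(\gamma)/h)$. We now follow Young \cite{You}. The sums
\[
I_n:=\sum_{0\le i<2^n}(\ell_{r_{i+1}}-\ell_{r_i})(Z_{r_i}),\qquad r_i:=i2^{-n}t,
\]
converge to the integral in \eqref{e:youngbound}. By \eqref{e:ell} and H\"older's inequality,
\[
|I_0|\le Ch^\alpha,\qquad|I_{n+1}-I_n|\le C(2^{-n}h)^\alpha\,2^{n(1-1/k)}\,\|Z\|_{\kvar;[0,t]}.
\]
These bounds are summable because $\alpha+1/k>1$, and \eqref{e:youngbound} follows.

\textbf{Step 3.} We construct the weight. Let $\mu:=C_1h^{\alpha-1}$ and
\[
G(t,y):=\sup_{\gamma\in\Gamma(t,y)}\Big\{\mu(\gamma^1_0-\gamma^2_0)+\int_0^tF(r,\gamma_r)\,dr\Big\},\qquad(t,y)\in[0,h]\times\R^2.
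\]
The function $F$ is bounded and Lipschitz, with constants that may depend on $\dot{\mathrm X}$ and on the data. Translating, restricting and extending paths shows that $G$ is Lipschitz. Also $G(t,y_1+1,y_2+1)=G(t,y)$. Furthermore, almost everywhere,
\begin{equation}\label{e:G}
\partial_{y_1}G\ge0,\qquad\partial_{y_2}G\le0,\qquad\partial_tG\ge F,\qquad|G-\mu(y_1-y_2)|\le Ch^\alpha.
\end{equation}
The first two inequalities hold because $\Gamma(t,y)$ grows when $y_1$ increases or $y_2$ decreases. The third follows by extending a path of $\Gamma(t,y)$ with the constant value $y$. For the fourth, note that $\mu(\gamma^1_0-\gamma^2_0)=\mu(y_1-y_2)-\mu D(\gamma)$. Then \eqref{e:youngbound} gives the upper bound, and the constant path gives the lower bound.

We may assume that $G$ is smooth. To see this, extend $G$ affinely in $t$ outside $[0,h]$ with slope $\sup F$, mollify, and add $h^\alpha t$. Since $F$ is uniformly continuous, \eqref{e:G} still holds if the mollification scale is small enough.

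Set $e(t,x):=\exp(-G(t,Y_1,Y_2))$. This function is periodic in $x$. Since $|Y_1-Y_2|\le Ch$, we have
\begin{equation}\label{e:e}
|\log e|\le Ch^\alpha.
\end{equation}

\textbf{Step 4.} We show that
\begin{equation}\label{e:sub}
\partial_t(we)+\partial_x(bwe)\le0\quad\text{on }(0,h)\times\T.
\end{equation}
The pair $(u_1,u_2)$ is of bounded variation in $(t,x)$. Moreover, $Y_i=\mathsf Y(t,x,u_i)$, where the $C^1$ function $\mathsf Y$ is constant along \eqref{e:char}. Thus $we$ and $bwe=(A(u_2)-A(u_1))e$ are $C^1$ functions of $(t,x,u_1,u_2)$, and Proposition~\ref{prop:chain} applies. We examine the diffuse part and the jump part separately.

The diffuse part of the equation for $u_i$ is $\widetilde D_tu_i+A'(u_i)\widetilde D_xu_i=g(x,u_i)\dot{\mathrm X}\,dt\,dx$. It implies $\widetilde D_tY_i+A'(u_i)\widetilde D_xY_i=0$. By \eqref{e:w} and \eqref{e:F}, the diffuse part of the left-hand side of \eqref{e:sub} equals
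\[
we\Big[(F-\partial_tG)\,dt\,dx-\partial_{y_1}G\,\big(b-A'(u_1)\big)\widetilde D_xY_1-\partial_{y_2}G\,\big(b-A'(u_2)\big)\widetilde D_xY_2\Big].
\]
We have $\widetilde D_xY_i\ge0$, so each of the three terms is nonpositive by \eqref{e:w} and \eqref{e:G}.

Let $(\nu_t,\nu_x)$ be the normal to the jump set of $(u_1,u_2)$. All statements below hold $\mathcal H^1$-a.e.\ on this set. The Rankine--Hugoniot conditions force $\nu_x\ne0$. Choose $\nu_x>0$ and set $\sigma:=-\nu_t/\nu_x$. The traces satisfy $u_i^+\le u_i^-$ by the entropy condition, and $Y_i^+\ge Y_i^-$ because $D_xY_i\ge0$. By \eqref{e:w},
\[
j:=w^+(b^+-\sigma)=w^-(b^--\sigma).
\]
Hence the jump part in \eqref{e:sub} has density $\nu_x\,j\,(e^+-e^-)$. There are three cases.
\begin{itemize}
\item Only $u_1$ jumps. Then $b^+=A[u_1^+,u_2]\ge A[u_1^+,u_1^-]=\sigma$, so $j\ge0$. Since $Y_2$ does not jump, $e^+\le e^-$.
\item Only $u_2$ jumps. Then $b^-=A[u_1,u_2^-]\le A[u_2^+,u_2^-]=\sigma$, so $j\le0$. Since $Y_1$ does not jump, $e^+\ge e^-$.
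\item Both jump. Then $A[u_1^-,u_1^+]=\sigma=A[u_2^-,u_2^+]$ and $u_1^\pm\le u_2^\pm$. Strict convexity gives $u_1^\pm=u_2^\pm$, so $j=0$.
\end{itemize}
This proves \eqref{e:sub}. Therefore $t\mapsto\int_\T we\,dx$ is nonincreasing, and \eqref{e:e} completes the proof.
\end{proof}

\begin{corollary}\label{cor:lip}
If $\alpha+1/k>1$, then for all $u_0,\tilde u_0\in\mathcal B_R$ and $0\le s\le t\le T$,
\begin{equation}\label{e:lip}
\|S^{\mathrm X}_{s,t}u_0-S^{\mathrm X}_{s,t}\tilde u_0\|_1\le C\|u_0-\tilde u_0\|_1.
\end{equation}
\end{corollary}

\begin{proof}
By \eqref{e:bounds} and iteration, it suffices to treat $0<t-s\le h_0$. By density, we may take smooth data. Let $h_n:=2^{-n}(t-s)$ for $n\ge1$. By \eqref{e:smoothing}, Proposition~\ref{prop:scale} applies on each interval $[s+h_n,s+2h_n]$, with a constant $V$ independent of $n$. The product of the factors $e^{Ch_n^\alpha}$ is bounded, and both solutions are $L^1$-continuous at time $s$.
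\end{proof}

To compare different drivers, we estimate the error of one step of the splitting scheme of \cite{HR}.

\begin{lemma}\label{lem:split}
If $u_0\in\mathcal B_R$ has bounded variation, then
\begin{equation}\label{e:split}
\big\|S^{\mathrm X}_{s,t}u_0-\phi_{s,t}(\cdot,\Sigma_{t-s}u_0)\big\|_1\le C(1+\TV(u_0))\,|t-s|^{1+\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
Let $h:=t-s$, $u_r:=S^{\mathrm X}_{s,r}u_0$ and $v_r:=\psi_{s,r}(\cdot,u_r)$ for $r\in[s,t]$. By Lemma~\ref{lem:flow}, $|u-v|+|\partial_x\psi|\le Ch^\alpha$. Since $\partial_r\psi+\partial_u\psi\,g\dot{\mathrm X}=0$, Proposition~\ref{prop:chain} gives
\[
\widetilde D_rv+A'(u)\widetilde D_xv=A'(u)\,\partial_x\psi\,dr\,dx.
\]
The jumps of $v$ travel at the speed $A[u^-,u^+]$. Because $\psi$ is increasing, they satisfy $v^+<v^-$.

Let $\eta$ be smooth and convex with $|\eta'|\le1$, and let $q'=\eta'A'$. For $v^+<v^-$, the convexity of $A$ gives
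\[
q(v^+)-q(v^-)\le A[v^-,v^+]\big(\eta(v^+)-\eta(v^-)\big).
\]
Both $|A'(u)-A'(v)|$ and $|A[u^-,u^+]-A[v^-,v^+]|$ are at most $Ch^\alpha$. Adding the diffuse and jump parts, we find
\[
\partial_r\eta(v)+\partial_xq(v)\le Ch^\alpha\big(|D_xv|+dr\,dx\big).
\]
By \eqref{e:bounds}, the right-hand side has mass at most $C(1+\TV(u_0))h^{1+\alpha}$. We let $\eta$ approach the Kruzhkov entropies and apply Proposition~\ref{prop:kuz}, which gives the same bound for $\|v_t-\Sigma_hu_0\|_1$. It remains to compose with the Lipschitz map $\phi_{s,t}$.
\end{proof}

We can now pass to rough drivers.

\begin{theorem}\label{thm:wp}
Assume \ref{Hg}, \ref{HA} and $\alpha+1/k>1$. For every $\mathbf X\in\mathscr C^\alpha$ there are maps $S^{\mathbf X}_{s,t}:L^\infty(\T)\to L^\infty(\T)$, $0\le s\le t\le T$, with the following properties.
\begin{itemize}
\item[(i)] If the lifts of smooth paths $\mathrm X^n$ converge to $\mathbf X$ in $\mathscr C^\alpha$, and $u_0^n\to u_0$ in some $\mathcal B_R$, then
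\[
\sup_{s\le t}\|S^{\mathrm X^n}_{s,t}u_0^n-S^{\mathbf X}_{s,t}u_0\|_1\to0.
\]
\item[(ii)] The maps preserve order, are $L^1$-continuous in $t$, and satisfy $S^{\mathbf X}_{r,t}S^{\mathbf X}_{s,r}=S^{\mathbf X}_{s,t}$. The estimates \eqref{e:bounds}, \eqref{e:lip} and \eqref{e:split} hold, uniformly over $\|\mathbf X\|_\alpha\le K$.
\item[(iii)] The map $(\mathbf X,u_0)\mapsto S^{\mathbf X}_{0,\cdot}u_0$ is continuous from $\mathscr C^\alpha\times\mathcal B_R$ to $C([0,T];L^1(\T))$. If $\|\mathbf X\|_\alpha,\|\widetilde{\mathbf X}\|_\alpha\le K$ and $u_0\in\mathcal B_R$, then
\begin{equation}\label{e:holder}
\|S^{\mathbf X}_{s,t}u_0-S^{\widetilde{\mathbf X}}_{s,t}u_0\|_1\le C(1+\TV(u_0))\,\varrho_\alpha(\mathbf X,\widetilde{\mathbf X})^\alpha.
\end{equation}
\item[(iv)] $S^{\mathbf X}$ is the only family of maps that has the flow property and satisfies \eqref{e:bounds}, \eqref{e:lip} and \eqref{e:split} on every $\mathcal B_R$.
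\end{itemize}
We call $u_t:=S^{\mathbf X}_{0,t}u_0$ the solution of Eq.~\eqref{e:main}.
\end{theorem}

\begin{proof}
\textbf{Step 1.} We prove \eqref{e:holder} for smooth drivers, using the usual error formula for Lipschitz flows (cf.\ \cite[Chapter~2]{Bre}). Write $S,\widetilde S$ for the two solution maps and $\varrho>0$ for the distance between the drivers. Divide $[s,t]$ into $n\le1+T/\varrho$ equal intervals $[t_i,t_{i+1}]$ of length $h\le\varrho$. With $\tilde u_i:=\widetilde S_{s,t_i}u_0$,
\begin{equation}\label{e:fan}
S_{s,t}u_0-\widetilde S_{s,t}u_0=\sum_{i=0}^{n-1}\Big(S_{t_{i+1},t}S_{t_i,t_{i+1}}\tilde u_i-S_{t_{i+1},t}\widetilde S_{t_i,t_{i+1}}\tilde u_i\Big).
\end{equation}
By \eqref{e:bounds}, \eqref{e:lip}, \eqref{e:split} and Lemma~\ref{lem:flow}, each term has $L^1$ norm at most $C(1+\TV(u_0))h^{1+\alpha}+C\varrho h^\alpha$. Since $\varrho\le2K$, summation gives \eqref{e:holder}.

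\textbf{Step 2.} Let $\mathrm X^n\to\mathbf X$. If $u_0$ has bounded variation, Step~1 shows that $S^{\mathrm X^n}_{s,t}u_0$ is a Cauchy sequence, uniformly in $(s,t)$. It also shows that the limit does not depend on the approximating sequence. Such data are dense in $\mathcal B_R$, and the constant in \eqref{e:lip} does not depend on $n$. This proves (i). The properties in (ii) and the estimate \eqref{e:holder} pass to the limit. The continuity in (iii) follows from \eqref{e:lip}, \eqref{e:holder} and density.

\textbf{Step 3.} Let $S$ and $\widetilde S$ be two families as in (iv), for the same $\mathbf X$. For $u_0$ of bounded variation, \eqref{e:fan} gives $\|S_{s,t}u_0-\widetilde S_{s,t}u_0\|_1\le C(1+\TV(u_0))h^\alpha$ for arbitrarily small $h$. By density, $S=\widetilde S$.
\end{proof}

\subsection{Ill-posedness below the threshold}\label{subsec:ill}

Here the driver is scalar and the flux need not be convex. We assume that the flux is flat at one point, and that the driver oscillates at all times and scales.

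\begin{assumptionp}{$(H'_{A,k})$}\label{HA'}
The flux $A\in C^2(\R)$ is not affine, $k>1$, and there is a point $z_0$ such that $|A''(z)|\le C|z-z_0|^{k-1}$ near $z_0$.
\end{assumptionp}

\begin{assumptionp}{$(H_X)$}\label{HX}
The path $X:[0,1]\to\R$ starts at $0$, and $H\in(0,1)$. For every sufficiently small $\delta>0$, the path is $(H-\delta)$-H\"older continuous, and there are $N,\tau_*>0$ with the following property. For $0<\tau\le\tau_*$, every closed interval of length $N\tau$ in $[0,\frac12]$ contains a time $t$ such that $|X_{t+\tau}-X_t|\ge\tau^{H+\delta}$.
\end{assumptionp}

We first normalize the flux. The class of equations with $g$ independent of $x$ is invariant under affine changes of $u$, the reflection $x\mapsto-x$, and Galilean changes of frame. We may thus assume that $z_0=0$, $A(0)=A'(0)=0$, and $A(u_*)>0$ for some $u_*>0$. By Sard's theorem, the function $u\mapsto A(u)/u$ on $(0,u_*)$ has a regular value in $(0,A(u_*)/u_*)$. Rescale $u$ so that this value is first attained at $u=1$. Then
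\[
A(1)>0,\qquad A(u)<A(1)u\ \text{ for }0<u<1,\qquad A'(1)>A(1).
\]
Define, the second function only for $z$ near $0$,
\[
\sigma(z):=A[z,1],\qquad\Lambda(z):=\frac1{\sigma(z)-A'(z)}.
\]
We have $\sigma(u)>\sigma(0)$ on $(0,1]$ and $\sigma'(0)=A(1)>0$. Since $A''(0)=0$, we also have $\Lambda(0)=-\Lambda'(0)=1/A(1)$. Hence there is $\varepsilon_0\in(0,\frac14]$ such that, for $|z|\le2\varepsilon_0$,
\begin{equation}\label{e:shock}
\sigma(u)>\sigma(z)\ \text{ for }z<u\le1,\qquad c\le\Lambda(z)\le C,\qquad c\le-\Lambda'(z)\le C.
\end{equation}
The first inequality is Oleinik's chord condition for a shock with left state $1$ and right state $z$.

Fix $g\in C_c^\infty((-1,1))$ such that $g(u)=u$ for $|u|\le\frac12$. We consider families of maps $\phi_t:\R\to\R$, $t\in[0,T]$, where $\phi_0=\mathrm{id}$, the functions $\phi$ and $\partial_v\phi$ are jointly continuous, and
\begin{equation}\label{e:phi}
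0<\partial_v\phi_t\le2,\qquad\phi_t(\pm1)=\pm1,\qquad\phi_t(v)=e^{X_t}v\ \text{ for }|v|\le\tfrac14,\qquad|X_t|\le\tfrac12.
\end{equation}
For a continuous scalar driver $X$, the flow of $d\phi=g(\phi)\,dX$ is the flow of the vector field $g$ evaluated at time $X_t$. It satisfies \eqref{e:phi} as long as $|X_t|$ is small.

Fix a smooth function $\chi:\R\to[0,1]$ that equals $0$ on $(-\infty,\frac14]$ and $1$ on $[\frac38,\infty)$. We call a pair $(p,f)$ \emph{admissible} if $|p|\le\frac18$, the function $f\in C^1(\R)$ is supported in $[-\frac18,\frac18]$, and
\begin{equation}\label{e:adm}
|f|\le\varepsilon_0,\qquad|f|^{k-1}|f'|\le1.
\end{equation}
With $\bar f:=f+\chi$, define the characteristics and the classical solution issued from $\bar f$ by
\[
\sx_t(y):=y+\int_0^tA'(\phi_r(\bar f(y)))\,dr,\qquad u^f(t,\sx_t(y)):=\phi_t(\bar f(y)).
\]
Set $J(t,y):=\partial_y\sx_t(y)$. Finally, let $\xi$ solve
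\begin{equation}\label{e:xi}
\dot\xi=\sigma(u^f(t,\xi)),\qquad\xi(0)=p,
\end{equation}
and let $U_t(p,f)\in\mathcal B_1$ be the periodic function that equals $1$ on $[-\frac12,\xi(t))$ and $u^f(t,\cdot)$ on $[\xi(t),\frac12)$.

\begin{lemma}\label{lem:oneshock}
There is $T_0\in(0,1]$, depending only on $A$ and $\chi$, such that the following holds for $T\le T_0$, all $\phi$ satisfying \eqref{e:phi}, and all admissible $(p,f)$.
\begin{itemize}
\item[(i)] $U$ is well defined on $[0,T]$, and $\frac12\le J\le2$, $|\partial_tJ|\le C$. The function $U_t\in L^1(\T)$ depends continuously on $(p,f,\phi)$, for the uniform topology on $f$ and $\phi$.
\item[(ii)] If $\phi$ is the flow of a smooth driver, then $U$ is the entropy solution of \eqref{e:main}.
\item[(iii)] Let $y\mapsto t(y)\in[0,T]$ be a $C^1$ solution, with $t(p)=0$, of
\begin{equation}\label{e:label}
t'(y)=J(t(y),y)\,\Lambda\big(e^{X_{t(y)}}f(y)\big).
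\end{equation}
Then $\xi(t(y))=\sx_{t(y)}(y)$. In other words, the shock meets the characteristic issued from $y$ at time $t(y)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\partial_tJ=A''(\phi_t(\bar f))\,\partial_v\phi_t(\bar f)\,\bar f'$. This is bounded by \ref{HA'}, \eqref{e:phi} and \eqref{e:adm}. So $\frac12\le J\le2$ for small $T_0$, and $u^f$ is well defined, with a bounded continuous derivative in $x$. Hence \eqref{e:xi} has a unique solution. Uniform convergence of $f$ and $\phi$ implies that of $u^f$, and then that of $\xi$ by Gronwall's lemma. This proves (i).

All speeds are bounded by $\max_{[-1,1]}|A'|$. For small $T_0$, the shock therefore meets only characteristics with $|y|<\frac14$, and $U=1$ near $x=\pm\frac12$. The right state of the shock lies in $[-2\varepsilon_0,2\varepsilon_0]$. Thus (ii) follows from \eqref{e:shock} and Proposition~\ref{prop:kru}(i).

The right-hand side of \eqref{e:label} lies between two positive constants. We decrease $T_0$ so that $y$ varies by less than $\frac18$ along any solution with values in $[0,T_0]$. The inverse function $y(t)$ satisfies $J\dot y=\sigma-A'$. Hence $t\mapsto\sx_t(y(t))$ solves \eqref{e:xi}, which gives (iii).
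\end{proof}

\begin{theorem}\label{thm:ill}
Assume \ref{HA'} and \ref{HX} with $H+1/k<1$. Let $0<T\le T_0$ and let $\phi$ satisfy \eqref{e:phi} on $[0,T]$. Then there are admissible pairs $(p_1^n,f_n)$ and $(p_2^n,f_n)$ such that $U_0(p_1^n,f_n)$ and $U_0(p_2^n,f_n)$ converge in $\mathcal B_1$ to the same limit $u_0$, while
\begin{equation}\label{e:gap}
\inf_n\|U_T(p_1^n,f_n)-U_T(p_2^n,f_n)\|_1>0.
\end{equation}
Consequently, for all small $T$ and all $\alpha<H$, the map $(\mathrm X,u_0)\mapsto S^{\mathrm X}_{0,T}u_0$ has no continuous extension to $\mathscr C^\alpha\times\mathcal B_1$.
\end{theorem}

\begin{proof}
We construct $f$ and two solutions $t_1<t_2$ of \eqref{e:label} backward in $y$, in such a way that they merge after a finite distance. Constants may now depend on $X$, but not on $n$ or on the small number $\tau_0$ below. Choose $\kappa>0$ and then $\delta>0$ so small that
\begin{equation}\label{e:exp}
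(1+\kappa)(H-\delta)>H+\delta,\qquad\lambda:=H+\delta+\kappa+\frac{1+\kappa}k<1.
\end{equation}
Fix a nonzero function $\beta\in C_c^1((-1,0))$ with $0\le\beta\le1$ and $|\beta'|\le1$.

\textbf{Step 1.} We derive an equation for the delay $\tau:=t_2-t_1$. By Lemma~\ref{lem:oneshock}(i), \eqref{e:shock} and the mean value theorem,
\begin{equation}\label{e:tau}
\tau'(y)=-a(y)f(y)\big(X_{t_2(y)}-X_{t_1(y)}\big)+r(y),\qquad c\le a\le C,\quad|r|\le C|\tau|.
\end{equation}
On an interval where $f=0$ we have $t_1'=t_2'=\Lambda(0)$, so $\tau$ is constant. Note also that \eqref{e:label} at the point $y$ involves only $f(y)$ and $f'(y)$. We may therefore define $f$ progressively from right to left.

\textbf{Step 2.} We reduce the delay with one bump. Set $f=0$ on $[0,\infty)$, and start from
\[
y_0:=0,\qquad t_1(0):=T/2,\qquad t_2(0):=T/2+\tau_0.
\]
Suppose that $f,t_1,t_2$ have been constructed on $[y_n,0]$, with $t_1(y_n)\ge T/4$ and $\tau_n:=\tau(y_n)\in(0,\tau_0]$. Continue to the left with $f=0$. By \ref{HX}, after $t_1$ has decreased by at most $N\tau_n$, we reach a point $y'$ where
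\[
|X_{t_2(y')}-X_{t_1(y')}|\ge\tau_n^{H+\delta}.
\]
Let $\epsilon\in\{-1,1\}$ be the sign of this increment. Set $L:=\tau_n^{1+\kappa}$, $y_{n+1}:=y'-L$, and
\[
f(y):=-\epsilon\,L^{1/k}\beta\Big(\frac{y-y'}L\Big),\qquad y\in[y_{n+1},y'].
\]
This function satisfies \eqref{e:adm} if $\tau_0$ is small. Continue $t_1$ and $t_2$ over $[y_{n+1},y']$ by Peano's theorem.

On this interval each $t_i$ changes by at most $CL$. For small $\tau_0$, it follows that $\tau\in[\tau_n/2,2\tau_n]$ there. Also, $X_{t_2}-X_{t_1}$ changes by at most $CL^{H-\delta}$, which is less than $\frac12\tau_n^{H+\delta}$ by \eqref{e:exp}. Integrating \eqref{e:tau}, we obtain
\begin{equation}\label{e:gain}
\tau_n-\tau_{n+1}\ge cL^{1+1/k}\tau_n^{H+\delta}-CL\tau_n\ge c'\tau_n^{1+\lambda},\qquad\tau_{n+1}\ge\tau_n/2.
\end{equation}

\textbf{Step 3.} We show that the construction can be continued indefinitely. In the $n$-th step, $t_1$ and $y$ decrease by at most $C\tau_n$. By \eqref{e:gain},
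\[
\sum_{j=0}^n\tau_j\le C\sum_{j=0}^n\frac{\tau_j-\tau_{j+1}}{\tau_j^\lambda}\le C\int_0^{\tau_0}\frac{d\tau}{\tau^\lambda}\le C\tau_0^{1-\lambda}.
\]
For small $\tau_0$, we therefore have $t_1(y_n)\ge T/4$ for all $n$. Moreover $\tau_n\to0$, and the sequences $y_n$ and $t_1(y_n)$ converge.

\textbf{Step 4.} Let $f_n$ be the sum of the first $n$ bumps. With $f_n$ in place of $f$, the solutions $t_i$ extend to the left of $y_n$ with slope $\Lambda(0)=1/A(1)$. They vanish at
\[
p_i^n:=y_n-A(1)\,t_i(y_n).
\]
By the choice of $T_0$, we have $-\frac18\le p_i^n\le y_n\le0$, so the pairs $(p_i^n,f_n)$ are admissible. The sequences $p_1^n$ and $p_2^n$ have the same limit, and $f_n$ converges uniformly. Hence the two sequences of data have the same limit in $\mathcal B_1$.

By Lemma~\ref{lem:oneshock}(iii), the two shocks pass through $x=0$ at the times $T/2$ and $T/2+\tau_0$, for every $n$. Afterwards both travel at speed $A(1)$ into the state $0$. At time $T$, one solution thus equals $1$ and the other equals $0$ on an interval of length $A(1)\tau_0$. This proves \eqref{e:gap}.

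For the last assertion, let $\phi$ be the flow driven by $X$, and let smooth paths $\mathrm X^j$ converge to $X$ in $\mathscr C^\alpha$. For small $T$, the flow $\phi$ and the flows of $\mathrm X^j$ with $j$ large satisfy \eqref{e:phi}. By Lemma~\ref{lem:oneshock}, $S^{\mathrm X^j}_{0,T}U_0(p,f)\to U_T(p,f)$ for every admissible pair. A continuous extension would therefore map $(X,U_0(p,f))$ to $U_T(p,f)$, contradicting \eqref{e:gap}.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Stochastic flows}

Consider the It\^o equation \eqref{e:ito}, where $g$ satisfies \ref{Hg} and $A\in C^2$ has derivatives of polynomial growth. An \emph{entropy solution} is an adapted process $u$ with continuous paths in $L^1(\T)$ such that $\E\sup_{t\le T}\|u_t\|_{L^p}^p<\infty$ for all $p<\infty$ and, almost surely,
\begin{equation}\label{e:entropy}
\langle\eta(u_t)-\eta(u_s),\zeta\rangle\le\int_s^t\langle q(u),\zeta'\rangle\,dr+\int_s^t\langle\eta'(u)g(\cdot,u),\zeta\rangle\,dB_r+\frac12\int_s^t\langle\eta''(u)|g(\cdot,u)|^2,\zeta\rangle\,dr.
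\end{equation}
Here $s\le t$, the function $\eta\in C^2$ is convex, $q'=\eta'A'$, and $\zeta\ge0$ is smooth on $\T$. For each bounded datum there is a unique entropy solution \cite{DV}. The datum may also be random and $\mathcal F_0$-measurable \cite{DHV}.

\begin{definition}
A continuous stochastic flow for \eqref{e:ito} is a family of random maps $\Phi_t:L^\infty(\T)\to L^1(\T)$ with two properties. For each $t$ and $u_0$, the function $\Phi_tu_0$ equals the entropy solution at time $t$ almost surely. For each $t$, the map $\Phi_t$ is almost surely continuous on every $\mathcal B_R$.
\end{definition}

This definition is deliberately weak, which makes part (ii) below stronger. Part (i) gives more than the definition asks.

\begin{theorem}\label{thm:flow}
\leavevmode
\begin{itemize}
\item[(i)] Assume \ref{Hg} and \ref{HA} with $k<2$. Then \eqref{e:ito} has a continuous stochastic flow $\Phi_t=S_{0,t}$. Outside a single null set, the maps $S_{s,t}$ have the flow property, preserve order, and are $L^1$-Lipschitz on every $\mathcal B_R$, uniformly in $s\le t\le T$.
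\item[(ii)] Assume \ref{HA'} with $k>2$. Then there is $g\in C_c^\infty(\R)$ such that \eqref{e:ito}, driven by one Brownian motion, has no continuous stochastic flow.
\item[(iii)] Let $A\in C^4$ be convex and not affine, with $A''$ bounded. Then \eqref{e:ito} has a continuous stochastic flow for every $g$ satisfying \ref{Hg} if and only if $A''>0$ everywhere.
\end{itemize}
\end{theorem}

\begin{proof}
\textbf{Step 1.} We prove (i). Choose $\alpha\in(\frac13,\frac12)$ with $\alpha+1/k>1$. Let $\mathbf X\in\mathscr C^\alpha$ be the Stratonovich lift of $(t,B_t)$, and attach the coefficient $g_0:=-\frac12\sum_jg_j\partial_ug_j$ to the time component. Then $\phi$ is the flow of the It\^o equation $d\phi=g(x,\phi)\,dB$ (see \cite[Chapter~17]{FV}). In view of Theorem~\ref{thm:wp}, we only have to show that $u_t:=S^{\mathbf X}_{0,t}u_0$ is the entropy solution. It is adapted, since it depends continuously on $\mathbf X|_{[0,t]}$.

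Suppose first that $u_0$ has bounded variation. Divide $[s,t]$ into equal intervals $[t_i,t_{i+1}]$ of length $h$, and set
\[
\hat u_r:=\Sigma_{r-t_i}u_{t_i},\qquad\check u_r:=\phi_{t_i,r}(\cdot,\Sigma_hu_{t_i}),\qquad r\in[t_i,t_{i+1}).
\]
Both processes are adapted and bounded by a finite random constant. By \eqref{e:bounds} and Lemma~\ref{lem:flow}, both converge to $u$ in $L^1$, uniformly in $r$, as $h\to0$. On each interval we apply the deterministic entropy inequality to $\hat u$ and It\^o's formula to $\eta(\check u)$. We then sum over $i$ and use \eqref{e:split}. The result is \eqref{e:entropy} with $\hat u$ in the first integral, $\check u$ in the other two, and an additional error $C(\omega)h^\alpha$. As $h\to0$ all terms converge in probability, which gives \eqref{e:entropy}.

By \eqref{e:lip}, the inequality extends to every bounded $u_0$. The moment bounds follow from \eqref{e:entropy} with $\eta(u)=|u|^p$, $p\ge2$, and $\zeta=1$, by localization and the Burkholder--Davis--Gundy inequality.

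\textbf{Step 2.} We prove (ii). Take the normalization and the function $g$ of Subsection~\ref{subsec:ill}. Let $\phi$ be the flow of the It\^o equation $d\phi=g(\phi)\,dB$, and set $X_t:=B_t-t/2$. Let $\Theta$ be the first time at which $\sup_v\partial_v\phi_t=2$, or $|X_t|=\frac12$, or $t=T_0$. This is a positive stopping time, and \eqref{e:phi} holds on $[0,\Theta]$. By Lemma~\ref{lem:fbm}, $X$ almost surely satisfies \ref{HX} with $H=\frac12$. Note that $\frac12+\frac1k<1$.

Fix a deterministic admissible pair $(p,f)$. The process $U(p,f)$ is adapted on $[0,\Theta]$. The function $v:=\phi_t^{-1}(u^f)$ is $C^1$ in $(t,x)$ and solves $\partial_tv+A'(u^f)\partial_xv=0$. By the It\^o--Wentzell formula, $u^f$ solves \eqref{e:ito} at each point $x$, and so does the constant $1$. The shock curve is $C^1$, adapted and increasing. We apply It\^o's formula to $\eta(U)$ at each $x$, before and after the passage of the shock, and integrate against $\zeta$. This gives \eqref{e:entropy} on $[0,\Theta]$, because the usual boundary term along the shock is nonpositive by the chord condition in \eqref{e:shock}. After $\Theta$, continue $U$ by the entropy solution with datum $U_\Theta$ and noise $B_{\Theta+\cdot}-B_\Theta$. By uniqueness, $U(p,f)$ coincides on $[0,\Theta]$ with the entropy solution issued from $U_0(p,f)$.

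Suppose that $\Phi$ is a continuous stochastic flow, and choose $T>0$ with $\mathbb P(T\le\Theta)>0$. Almost surely on this event,
\[
\Phi_TU_0(p,f)=U_T(p,f)
\]
for all pairs in a fixed countable dense set of admissible pairs. Both sides are continuous in $(p,f)$, by the assumption on $\Phi$ and Lemma~\ref{lem:oneshock}(i). The identity therefore holds for all admissible pairs. By Theorem~\ref{thm:ill}, $\Phi_T$ is discontinuous on $\mathcal B_1$, a contradiction.

\textbf{Step 3.} We prove (iii). If $A''>0$ everywhere, then \ref{HA} holds with $k=1$. Otherwise $A''(z_0)=0$ for some $z_0$. Since $A''\ge0$, we also have $A'''(z_0)=0$, and \ref{HA'} holds with $k=3$.
\end{proof}

\begin{remark}
The point of discontinuity in (ii) depends on the Brownian path. There is thus no conflict with the $L^1$ contraction in expectation, which concerns data that do not anticipate the noise. In case (i), Theorem~\ref{thm:wp}(i) is a Wong--Zakai theorem that holds for all bounded data simultaneously.
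\end{remark}

\subsection{Fractional noise and higher dimensions}

\begin{corollary}\label{cor:fbm}
Let $A(u)=|u|^{k+1}$ with $k\ge1$, and let $X$ be a scalar fBm with Hurst index $H\in(0,1)$.
\begin{itemize}
\item[(i)] If $H>1-1/k$, then almost surely, for every $g\in C_b^\infty(\R)$, the conclusions of Theorem~\ref{thm:wp} hold for $du+\partial_xA(u)\,dt=g(u)\,dX_t$.
\item[(ii)] If $H<1-1/k$, there is $g\in C_c^\infty(\R)$ for which the following holds almost surely, for all small $T$. For every sequence of smooth paths $\mathrm X^j$ converging uniformly to $X$, the maps $S^{\mathrm X^j}_{0,T}$ fail to converge pointwise to a continuous map on $\mathcal B_1$.
\end{itemize}
\end{corollary}

\begin{proof}
For (i), apply Theorem~\ref{thm:wp} with $\alpha\in(1-1/k,H)$. For (ii), note that $A$ is already normalized as in Subsection~\ref{subsec:ill}, and that $X$ satisfies \ref{HX} by Lemma~\ref{lem:fbm}. By Lemma~\ref{lem:oneshock}, a pointwise limit maps $U_0(p,f)$ to $U_T(p,f)$. It is therefore discontinuous by Theorem~\ref{thm:ill}.
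\end{proof}

\begin{remark}\label{rem:multi}
In three or more dimensions, flat points cannot be avoided. Consider
\[
du+\operatorname{div}\mathbf A(u)\,dt=g(u)\,dB_t\quad\text{on }\R^d,\qquad d\ge3.
\]
Suppose that $\mathbf A$ is smooth and that $\nu\cdot\mathbf A$ is not affine for any unit vector $\nu$. This follows from the usual non-degeneracy conditions. Choose $\nu$ orthogonal to both $\mathbf A''(0)$ and $\mathbf A'''(0)$, as in \cite{Jun}. Periodic plane waves $u(t,\nu\cdot x)$ solve \eqref{e:ito} with the flux $\nu\cdot\mathbf A$, which satisfies \ref{HA'} with $k=3$. By Theorem~\ref{thm:flow}(ii), for a suitable $g\in C_c^\infty(\R)$ there is no continuous stochastic flow, even on these plane waves. Since $g$ has compact support, the growth of $\mathbf A$ plays no role here.
\end{remark}

\appendix

\section{Results on entropy solutions}\label{app:A}

The first proposition collects results of Kruzhkov \cite{Kru} and Dafermos \cite{Daf77}. See also \cite[Chapter~6, Sections~11.1 and~11.9]{Daf}.

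\begin{proposition}\label{prop:kru}
Let $A\in C^2$, let $g$ satisfy \ref{Hg}, and let $\mathrm X$ be smooth.
\begin{itemize}
\item[(i)] For every $u_0\in L^\infty(\T)$ at time $s$, Eq.~\eqref{e:main} has a unique bounded entropy solution $u\in C([s,T];L^1(\T))$. The solution maps form an order-preserving flow, and
\[
\|u_t-\tilde u_t\|_1\le\exp\Big(\|\partial_ug\|_\infty\int_s^t|\dot{\mathrm X}_r|\,dr\Big)\|u_0-\tilde u_0\|_1.
\]
The solution depends continuously on $A\in C^2_{\rm loc}$. If $u_0$ has bounded variation, then $u\in BV((s,T)\times\T)$. A piecewise $C^1$ function that solves the equation away from a $C^1$ curve, and satisfies the Rankine--Hugoniot and Oleinik chord conditions on it, is an entropy solution.
\item[(ii)] Let $\mathsf Y(t,x,z)$ be the position at time $s$ of the solution of \eqref{e:char} that equals $(x,z)$ at time $t$. Suppose that $A''>0$ and that $u_0$ is smooth. Take $u_t$ left-continuous and set $Y(t,x):=\mathsf Y(t,x,u_t(x))$. Then $Y(t,\cdot)$ is nondecreasing, and
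\[
(x,u_t(x))=(\sx_t,\su_t)\big(Y(t,x),u_0(Y(t,x))\big).
\]
\end{itemize}
\end{proposition}

Part (ii) expresses that minimal backward characteristics are classical and do not cross. The next result is Vol'pert's chain rule \cite[Theorem~3.96]{AFP}.

\begin{proposition}\label{prop:chain}
Let $W$ be a bounded vector-valued function of bounded variation on an open subset of $\R^2$. Let $J_W$ be its jump set, with normal $\nu$ and traces $W^\pm$, and let $\widetilde DW$ be the diffuse part of $DW$. For $\Psi\in C^1$, the function $\Psi(W)$ is locally of bounded variation, and
\[
D\Psi(W)=\nabla\Psi(W)\,\widetilde DW+\big(\Psi(W^+)-\Psi(W^-)\big)\,\nu\,\mathcal H^1|_{J_W}.
\]
In the first term, $W$ stands for its approximate limit. The two terms are the diffuse part and the jump part of $D\Psi(W)$.
\end{proposition}

The last result is a special case of the estimate of Bouchut--Perthame \cite{BP}, obtained by doubling variables.

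\begin{proposition}\label{prop:kuz}
Let $v\in C([s,t];L^1(\T))$ be bounded and of bounded variation, and let $\mu$ be a finite nonnegative measure on $(s,t)\times\T$. Suppose that, for every $c\in\R$,
\[
\partial_r|v-c|+\partial_x\big(\operatorname{sgn}(v-c)(A(v)-A(c))\big)\le\mu.
\]
Then $\|v_t-\Sigma_{t-s}v_s\|_1\le\mu((s,t)\times\T)$.
\end{proposition}

\section{An elementary fact about fractional Brownian motion}\label{app:B}

\begin{lemma}\label{lem:fbm}
Let $B^H$ be a scalar fBm with Hurst index $H\in(0,1)$, and let $a\in\R$. Almost surely, the path $t\mapsto B^H_t+at$ satisfies \ref{HX}.
\end{lemma}

\begin{proof}
It suffices to consider rational $\delta\in(0,H\wedge(1-H))$. Local $(H-\delta)$-H\"older continuity is classical. Choose integers $M$ and $N$ such that $M(H-\delta)>H+\delta$ and $N\delta>2M$, and set
\[
Q(t,\tau):=\max_{0\le j<N}\big|B^H_{t+(j+1)\tau}-B^H_{t+j\tau}\big|.
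\]
After division by $\tau^H$, these $N$ increments form a non-degenerate Gaussian vector whose law does not depend on $(t,\tau)$. Hence, for $\tau\in[2^{-n-1},2^{-n}]$,
\[
\mathbb P\big(Q(t,\tau)\le3\cdot2^{-n(H+\delta)}\big)\le C2^{-nN\delta}.
\]
The rectangle $[0,1]\times[2^{-n-1},2^{-n}]$ contains at most $C2^{2Mn}$ points of the grid $2^{-Mn}\mathbb Z^2$. By the Borel--Cantelli lemma, almost surely $Q>3\cdot2^{-n(H+\delta)}$ at all these points, for all large $n$.

Moving $(t,\tau)$ to a nearest grid point changes $Q$ by at most $C(\omega)2^{-nM(H-\delta)}=o(2^{-n(H+\delta)})$. Thus $Q(t,\tau)\ge2\tau^{H+\delta}$ for all $t\in[0,1]$ and all small $\tau$. The drift changes each increment by $|a|\tau=o(\tau^{H+\delta})$, and the times $t+j\tau$ lie in $[t,t+N\tau]$. This proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.

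\bibitem{BP} F.~Bouchut and B.~Perthame. Kru\v zkov's estimates for scalar conservation laws revisited. \emph{Trans. Amer. Math. Soc.} 350, 1998.

\bibitem{BGJ} C.~Bourdarias, M.~Gisclon and S.~Junca. Fractional $BV$ spaces and applications to scalar conservation laws. \emph{J. Hyperbolic Differ. Equ.} 11, 2014.

\bibitem{Bre} A.~Bressan. \emph{Hyperbolic Systems of Conservation Laws: The One-Dimensional Cauchy Problem}. Oxford University Press, 2000.

\bibitem{BLY} A.~Bressan, T.-P.~Liu and T.~Yang. $L^1$ stability estimates for $n\times n$ conservation laws. \emph{Arch. Ration. Mech. Anal.} 149, 1999.

\bibitem{Daf77} C.~M.~Dafermos. Generalized characteristics and the structure of solutions of hyperbolic conservation laws. \emph{Indiana Univ. Math. J.} 26, 1977.

\bibitem{Daf} C.~M.~Dafermos. \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th edition. Springer, 2016.

\bibitem{DHV} A.~Debussche, M.~Hofmanov\'a and J.~Vovelle. Degenerate parabolic stochastic partial differential equations: quasilinear case. \emph{Ann. Probab.} 44, 2016.

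\bibitem{DV} A.~Debussche and J.~Vovelle. Scalar conservation laws with stochastic forcing. \emph{J. Funct. Anal.} 259, 2010. Revised version: arXiv:1001.5415.

\bibitem{DGHT} A.~Deya, M.~Gubinelli, M.~Hofmanov\'a and S.~Tindel. A priori estimates for rough PDEs with application to rough conservation laws. \emph{J. Funct. Anal.} 276, 2019.

\bibitem{DF} J.~Diehl and P.~Friz. Backward stochastic differential equations with rough drivers. \emph{Ann. Probab.} 40, 2012.

\bibitem{EKMS} W.~E, K.~Khanin, A.~Mazel and Ya.~Sinai. Invariant measures for Burgers equation with stochastic forcing. \emph{Ann. of Math.} 151, 2000.

\bibitem{ES} S.~Esquivel and F.~Schwarzfischer. A priori bounds for the generalized parabolic Anderson model in the full subcritical regime. arXiv:2608.22911, 2026.

\bibitem{FN} J.~Feng and D.~Nualart. Stochastic scalar conservation laws. \emph{J. Funct. Anal.} 255, 2008.

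\bibitem{Fla} F.~Flandoli. \emph{Regularity Theory and Stochastic Flows for Parabolic SPDEs}. Gordon and Breach, 1995.

\bibitem{FG} P.~K.~Friz and B.~Gess. Stochastic scalar conservation laws driven by rough paths. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 33, 2016.

\bibitem{FV} P.~K.~Friz and N.~B.~Victoir. \emph{Multidimensional Stochastic Processes as Rough Paths}. Cambridge University Press, 2010.

\bibitem{Gas} P.~Gassiat. Non-uniqueness for reflected rough differential equations. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.

\bibitem{GS} B.~Gess and P.~E.~Souganidis. Scalar conservation laws with multiple rough fluxes. \emph{Commun. Math. Sci.} 13, 2015.

\bibitem{HP} M.~Hairer and \'E.~Pardoux. A Wong--Zakai theorem for stochastic PDEs. \emph{J. Math. Soc. Japan} 67, 2015.

\bibitem{Hof} M.~Hofmanov\'a. Scalar conservation laws with rough flux and stochastic forcing. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 4, 2016.

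\bibitem{HR} H.~Holden and N.~H.~Risebro. Conservation laws with a random source. \emph{Appl. Math. Optim.} 36, 1997.

\bibitem{Jun} S.~Junca. High frequency waves and the maximal smoothing effect for nonlinear scalar conservation laws. \emph{SIAM J. Math. Anal.} 46, 2014.

\bibitem{Kru} S.~N.~Kruzhkov. First order quasilinear equations in several independent variables. \emph{Math. USSR Sb.} 10, 1970.

\bibitem{LZZ} H.~Li, H.~Zhang and K.~Zhang. Reflected backward stochastic differential equations with rough drivers. arXiv:2407.17898, 2024.

\bibitem{LPS} P.-L.~Lions, B.~Perthame and P.~E.~Souganidis. Scalar conservation laws with rough (stochastic) fluxes. \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 1, 2013.

\bibitem{LY} T.-P.~Liu and T.~Yang. A new entropy functional for a scalar conservation law. \emph{Comm. Pure Appl. Math.} 52, 1999.

\bibitem{SS} J.~Sauer and R.~Steele. Pathwise global-in-time existence for the generalised KPZ equation in the full subcritical regime. arXiv:2609.09096, 2026.

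\bibitem{SaSt} B.~Saussereau and I.~L.~Stoica. Scalar conservation laws with fractional stochastic forcing: existence, uniqueness and invariant measure. \emph{Stochastic Process. Appl.} 122, 2012.

\bibitem{You} L.~C.~Young. An inequality of the H\"older type, connected with Stieltjes integration. \emph{Acta Math.} 67, 1936.

\end{thebibliography}

\end{document}
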